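\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\w}{\omega}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title[Sharp right tail for general weights]{Sharp right-tail deviations in last-passage percolation with general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

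\begin{document}

\begin{abstract}
We study the right tail of the last-passage time $G(x)$ in directed last-passage percolation on $\Z^d$, $d\ge2$. The i.i.d.\ weights may have any continuous law whose moment generating function has an open domain. At every macroscopic level between the shape function and the maximal weight, we prove that $\P\{G(x)\ge r\}$ is asymptotic to a constant times $|x|^{-d/2}e^{-I(x,r)}$, with a real analytic rate function $I$. Given such a deviation, the geodesic and its accumulated weight converge jointly to a Brownian bridge. We also show that $e^{-I}$ gives the tail within a factor $\exp\{C\log^2|x|\}$ throughout the moderate deviation range. The main tool is an exact renewal structure for the exponentially tilted geodesic. No solvability and no assumption on the limit shape are used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the right-tail large deviation probabilities of directed last-passage percolation (LPP) up to a factor $1+o(1)$, for general i.i.d.\ weights and in every dimension. It also describes the geodesic that produces the deviation.

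Sharp information about this tail has so far required special weights. For planar exponential LPP, Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS} obtained right-tail upper bounds with the correct constants from the increment-stationary process and an identity of Rains \cite{Rai}. One motivation for their method is that it avoids formulas for the law of the passage time, and so can be carried to other models. They singled out the matching lower bound for the bulk passage time as a step that it does not reach. For general weights there is no tractable stationary process either, and to our knowledge the large deviation probabilities were known only on the logarithmic scale.

We tilt the environment by $e^{\lambda G}$ and prove two facts. First, any $\lambda>0$, however small, raises the passage time by a macroscopic amount. Second, a path that is ahead by a macroscopic amount is rarely beaten by a long detour. The tilted geodesic therefore forgets its past, and it can be cut exactly into i.i.d.\ pieces with exponential tails.

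Our results are the following.
\begin{enumerate}[\normalfont (i)]\itemsep=1pt
\item The rate function is real analytic and strictly convex above the shape function, and leaves the shape function with slope zero (Theorem \ref{TRate}).
\item Exact asymptotics hold for the right tail and for the moment generating function (Theorem \ref{TTail}).
\item Given a right-tail deviation, the geodesic is asymptotically a Brownian bridge (Theorem \ref{TBridge}).
\item The rate function governs moderate deviations too, up to an error $O(\log^2|x|)$ in the exponent (Theorem \ref{TMod}). For exponential weights this supplies the lower bound asked for in \cite{EJS}, outside a polylogarithmic window (Remark \ref{RExp}).
\end{enumerate}
We do not find the order at which the rate function vanishes at the shape function, which should be $3/2$ in the plane. The error term in (ii) is not claimed to be uniform as the level descends to the shape function. The left tail is not treated.

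\subsection*{Notation and conventions}
For $x\in\R^d$, $|x|$ is the $\ell^1$ norm and $\bar x=(x_1,\dots,x_{d-1})$. The \emph{level} of $x\in\Z^d$ is $x_1+\dots+x_d$. The centered Gaussian density with covariance $\Sigma$ is $p_\Sigma$. Constants $c,C>0$ may change from line to line. They may depend on $d$, the weight law and the parameters fixed in each section.

\section{Model and main results}

\subsection{Last-passage times and the shape function}

Let $d\ge2$ and let $\{\w_x:x\in\Z^d\}$ be independent copies of a real random variable $\w$ with law $\nu$. We assume throughout that
\begin{equation}\label{EAss}
\nu\text{ has no atoms}\qquad\text{and}\qquad\{\lambda\in\R:\E[e^{\lambda\w}]<\infty\}\text{ is open}.
\end{equation}
This covers all bounded continuous laws, and the Gaussian, exponential and gamma laws. Write $\psi(\lambda)=\log\E[e^{\lambda\w}]$. Let $\lambda_c\in(0,\infty]$ be the right endpoint of its domain, and let $\w^*\le\infty$ be the essential supremum of $\w$. By \eqref{EAss},
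\begin{equation}\label{ESteep}
\psi(\lambda)-\lambda\rho\to\infty\quad\text{as }\lambda\uparrow\lambda_c,\quad\text{for each }\rho<\w^*.
\end{equation}

A path $\pi=(\pi_0,\dots,\pi_n)$ takes steps in $\{e_1,\dots,e_d\}$ and has weight $W(\pi)=\sum_{i=1}^n\w_{\pi_i}$. The last-passage time $G(x,y)$ is the largest weight of a path from $x$ to $y$, and $G(x)=G(0,x)$. Almost surely the maximizing path, called the geodesic, is unique. Passage times over disjoint ranges of levels are independent.

By Martin's shape theorem \cite[Theorem 5.1]{Mar}, there is a continuous, concave, homogeneous function $g$ on $\R_{\ge0}^d$ such that
\begin{equation}\label{EShape}
n^{-1}\max_{|x|=n}|G(x)-g(x)|\to0\quad\text{a.s.}
\end{equation}
Here and below, sums and maxima over $|x|=n$ run over $x\in\Z^d_{\ge0}$. Let $\cU=\{\xi\in\R^d_{>0}:|\xi|=1\}$.

\subsection{The limiting l.m.g.f.\ and the rate function}

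For $\zeta=(a,\lambda)\in\R^{d-1}\times[0,\lambda_c)$, define
\[
Z_n(\zeta)=\sum_{|x|=n}\E\bigl[e^{a\cdot\bar x+\lambda G(x)}\bigr],\qquad F(\zeta)=\lim_{n\to\infty}n^{-1}\log Z_n(\zeta).
\]
Bounding a maximum by a sum gives $Z_{m+n}\le Z_mZ_n$. Hence the limiting logarithmic moment generating function (l.m.g.f.) $F$ exists and is convex, and $Z_n\ge e^{nF}$. With $a_+=\max\{0,a_1,\dots,a_{d-1}\}$, the paths along the axes and the bound $F\le\log Z_1$ give
\begin{equation}\label{EFBnd}
a_++\psi(\lambda)\le F(a,\lambda)\le a_++\psi(\lambda)+\log d.
\end{equation}
For $x\in\R^d_{\ge0}$ and $r\in\R$, define the rate function
\begin{equation}\label{EI}
I(x,r)=\sup_{a\in\R^{d-1},\ 0\le\lambda<\lambda_c}\{a\cdot\bar x+\lambda r-|x|F(a,\lambda)\}.
\end{equation}
It is nonnegative, convex and homogeneous. Finally, set
\[
\cD=\R^{d-1}\times(0,\lambda_c),\qquad\cR=\{(\bar\xi,\rho):\xi\in\cU,\ g(\xi)<\rho<\w^*\}.
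\]

\begin{thm}\label{TRate}
The following statements hold.
\begin{enumerate}[\normalfont (a)]
\item $F$ is real analytic on $\cD$, and its Hessian $\Sigma(\zeta)$ is positive definite. The limit $A(\zeta)=\lim_ne^{-nF(\zeta)}Z_n(\zeta)\in[1,\infty)$ exists and is real analytic on $\cD$.
\item $\nabla F$ is an analytic diffeomorphism of $\cD$ onto $\cR$. On $\cR$, the function $(\bar\xi,\rho)\mapsto I(\xi,\rho)$ is positive and real analytic, with positive definite Hessian.
\item For each $\xi\in\cU$, $I(\xi,\rho)=0$ when $\rho\le g(\xi)$, and $I(\xi,g(\xi)+\epsilon)=o(\epsilon)$ as $\epsilon\downarrow0$.
\end{enumerate}
\end{thm}

For planar exponential and geometric weights, the rate function is explicit \cite{Sep,Joh}. For general weights, existence and convexity of a rate function come from subadditivity; see \cite{GS} for polymers and \cite{Aga} for large deviation principles in LPP. Regularity of $g$ itself is delicate. Its differentiability in the plane was proved only recently \cite{JRS}, by adapting an argument of \cite{OAI}. By contrast, Theorem \ref{TRate} shows that every positive level set of $I$ in $\cR$ is analytic and has nonvanishing curvature.

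\subsection{Exact asymptotics for the right tail}

\begin{thm}\label{TTail}
Let $x\in\Z^d_{\ge0}$ and $n=|x|\to\infty$.
\begin{enumerate}[\normalfont (a)]
\item Uniformly for $(\bar x,r)/n$ in compact subsets of $\cR$,
\[
\P\{G(x)\ge r\}=(1+o(1))\,\frac{A(\zeta)}{\lambda\sqrt{(2\pi n)^d\det\Sigma(\zeta)}}\,e^{-I(x,r)},
\]
where $\zeta=(a,\lambda)$ solves $\nabla F(\zeta)=(\bar x,r)/n$.
\item Fix $\lambda\in(0,\lambda_c)$. Uniformly for $x/n$ in compact subsets of $\cU$,
\[
\E[e^{\lambda G(x)}]=(1+o(1))\,\frac{A(\zeta)}{\sqrt{(2\pi n)^{d-1}\det\nabla_a^2F(\zeta)}}\,e^{nF(\zeta)-a\cdot\bar x},
\]
where $\zeta=(a,\lambda)$ and $a$ is the unique solution of $\nabla_aF(a,\lambda)=\bar x/n$.
\end{enumerate}
\end{thm}

Part (a) is the analogue for LPP of the Bahadur--Rao theorem \cite{BR}. In planar exponential LPP, estimates of comparable precision are available through the Laguerre ensemble \cite{Joh,BG}. In that model the exponent in (b) is the function $\mathcal L^\lambda$ of \cite{EJS}. For fixed $\lambda$, the upper bound in \cite[Lemma 3.1]{EJS} therefore exceeds the true l.m.g.f.\ by $\frac12\log n+O(1)$.

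\subsection{The geodesic under a right-tail deviation}

Let $\gamma$ be the geodesic from $0$ to $x$, where $|x|=n$. Define a process in $\R^d$ by
\[
X_n(t)=n^{-1/2}\bigl[\bigl(\bar\gamma_{tn},\,W(\gamma_0,\dots,\gamma_{tn})\bigr)-t\,(\bar x,r)\bigr]\quad\text{for }tn\in\{0,\dots,n\},
\]
and extend it to $t\in[0,1]$ by linear interpolation.

\begin{thm}\label{TBridge}
Suppose that $n\to\infty$ and $(\bar x,r)/n\to\nabla F(\zeta)$ for some $\zeta=(a,\lambda)\in\cD$. Conditionally on $\{G(x)\ge r\}$, the pair $(X_n,G(x)-r)$ converges in distribution in $C([0,1],\R^d)\times\R$. Its limit consists of a Brownian bridge with covariance matrix $\Sigma(\zeta)$ and an independent exponential variable of rate $\lambda$.
\end{thm}

In Poissonian LPP, Deuschel and Zeitouni \cite{DZ} showed that the conditioned geodesic stays within distance $o(n)$ of the diagonal. For exponential weights, Basu and Ganguly \cite{BG} found that this distance has order $n^{1/2}$. Gaussian and Brownian bridge limits in the directed landscape are due to Liu \cite{Liu} and to Ganguly, Hegde and Zhang \cite{GHZ}. See \cite{BT} for recent work on passage times in conditioned exponential LPP. All of these results concern solvable models.

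\subsection{Moderate deviations}

\begin{thm}\label{TMod}
For each $\rho_1<\w^*$ there is a constant $C$ such that
\[
e^{-I(x,r)-C\log^2|x|}\le\P\{G(x)\ge r\}\le e^{-I(x,r)}
\]
for all $x\in\Z^d_{\ge0}$ with $|x|\ge2$ and all $r\le\rho_1|x|$.
\end{thm}

Thus $-\log\P\{G(x)\ge r\}$ is asymptotic to $I(x,r)$ whenever the latter is much larger than $\log^2|x|$. The content is in the lower bound, whose proof adapts the convex hull method of Alexander \cite{Ale}. For general planar weights, tail exponents were obtained in \cite{GH} under assumptions on curvature and concentration.

\begin{rem}\label{RExp}
Take $d=2$ and $\mathrm{Exp}(1)$ weights. By Theorem \ref{TMod}, $I$ is the rate function that was computed by stationary couplings in \cite{Sep}. Let $\sigma(x)=(\sqrt{x_1}+\sqrt{x_2})^{4/3}(x_1x_2)^{-1/6}$. Expanding $I$ at the shape function gives, for $x/|x|$ in a compact subset of $\cU$ and $0\le s\le c|x|^{2/3}$,
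\[
\log\P\{G(x)\ge g(x)+\sigma(x)s\}\ge-\tfrac43s^{3/2}-Cs^2|x|^{-1/3}-C\log^2|x|.
\]
This matches \cite[Theorem 2.2]{EJS} once $s\gg(\log|x|)^{4/3}$. The constant $4/3$ is known from random matrix methods \cite{BBBK}. The derivation here uses no distributional formula.
\end{rem}

\section{Proof of Theorem \ref{TRate}}\label{SRate}

Proposition \ref{PStrict} shows that a weak tilt has a macroscopic effect. Sections \ref{SWords}--\ref{SRen} turn this into a renewal structure. Their outline follows the Ornstein--Zernike theory of self-avoiding walks and random lines \cite{CC,CIV}. The new object is the conditional probability that a weighted path is a geodesic.

\subsection{A strict lower bound for the l.m.g.f.}

Fix $b\in\R^d$. The \emph{score} of a path is $S(\pi)=W(\pi)-b\cdot(\pi_n-\pi_0)$. Put
\[
S(x)=G(x)-b\cdot x,\qquad H_n=\max_{|x|=n}S(x),\qquad z_n(\lambda)=\sum_{|x|=n}\E[e^{\lambda S(x)}].
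\]
Let $f(\lambda)=\lim_nn^{-1}\log z_n(\lambda)$ for $\lambda\in(0,\lambda_c)$. Then
\begin{equation}\label{EfF}
f(\lambda)=F(a,\lambda)-\lambda b_d\quad\text{when }a_i=\lambda(b_d-b_i)\text{ for }i<d.
\end{equation}
By \eqref{EShape}, $H_n/n$ converges a.s.\ to $\alpha=\sup_{\xi\in\cU}\{g(\xi)-b\cdot\xi\}$. Continuing an optimal path from its endpoint shows that $\E[e^{\lambda H_n}]$ is supermultiplicative in $n$. Hence
\begin{equation}\label{ESand}
\E[e^{\lambda H_n}]\le e^{nf(\lambda)}\le z_n(\lambda)\le(n+1)^{d-1}\E[e^{\lambda H_n}].
\end{equation}

\begin{lem}\label{LSmall}
The function $f$ is convex, and $f(\lambda)/\lambda$ decreases to $\alpha$ as $\lambda\downarrow0$.
\end{lem}

\begin{proof}
By \eqref{ESand}, $f(\lambda)=\lim_nn^{-1}\log\E[e^{\lambda H_n}]$. This gives convexity, monotonicity of $f(\lambda)/\lambda$, and $f(\lambda)\ge\lambda\alpha$.

Fix $\epsilon>0$. Truncating the weights at $\pm\log^2m$ changes $H_m$ with probability at most $e^{-c\log^2m}$. After truncation, each level affects $H_m$ by at most $2\log^2m$. The bounded difference inequality then gives $\P\{H_m\ge(\alpha+\epsilon)m\}\le e^{-c\log^2m}$ for large $m$. Take $\lambda=(\log m)^{3/2}/m$. Jensen's inequality gives $\E[e^{2\lambda H_m}]\le e^{C\lambda m}$. By Cauchy--Schwarz, $\E[e^{\lambda H_m}]\le2e^{\lambda(\alpha+\epsilon)m}$ for large $m$. Now \eqref{ESand} yields $f(\lambda)/\lambda\le\alpha+\epsilon+o(1)$.
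\end{proof}

\begin{prop}\label{PStrict}
For all $b\in\R^d$ and $\lambda\in(0,\lambda_c)$, we have $f(\lambda)>\lambda\alpha$.
\end{prop}

The idea is that a rare gain of logarithmic size can be placed at polynomially many locations, and this freedom pays for part of its cost.

\begin{proof}
Adding a multiple of $(1,\dots,1)$ to $b$, we may assume $\alpha=0$. Then $f\ge0$. Suppose that $f$ has a zero, and let $\beta>0$ be the supremum of its zeros.

With $b_*=\min_ib_i$, \eqref{EFBnd} gives $0\le f(\lambda)-\psi(\lambda)+\lambda b_*\le\log d$. If $b_*\ge\w^*$, this would force $f(\lambda)\to-\infty$ as $\lambda\to\infty$, since $\nu$ has no atoms. So $b_*<\w^*$, and \eqref{ESteep} gives $\beta<\lambda_c$. Hence $f(\beta)=0$, and \eqref{ESand} implies
\begin{equation}\label{ECrit}
\P\{H_n\ge t\}\le e^{-\beta t},\qquad z_n(\beta)\le(n+1)^{d-1}.
\end{equation}

\emph{Step 1: rich sites.} Let $\mu=\beta+\beta/(4d+4)$. There exist $m$ and $t_0>0$ such that $\P\{H_m\ge t_0\}\ge e^{-\mu t_0}$. Otherwise $\sup_m\E[e^{\lambda H_m}]$ would be finite for $\lambda<\mu$, and $f$ would vanish beyond $\beta$. For a large integer $j$, set
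\[
M=jm,\qquad t=jt_0,\qquad\ell=\lfloor e^{\beta t/(d+1)}\rfloor,
\]
so that $M=O(\log\ell)$. Call a site \emph{rich} if some path of $M$ steps from it has score at least $t$. By concatenation and \eqref{ECrit}, the probability $p$ of being rich lies in $[e^{-\mu t},e^{-\beta t}]$. Therefore
\begin{equation}\label{Ep}
p\le\ell^{-d-1},\qquad pe^{\beta t}\ge(\ell+1)^{-1/4}.
\end{equation}
For a multiple $n$ of $M$, let $\cC_n$ be the event that $\Z^d_{\ge0}$ has no rich site on the levels $0,M,\dots,n-M$. It depends on the levels $1,\dots,n$.

\emph{Step 2: rich sites can be avoided.} We claim that, for large $j$,
\begin{equation}\label{EClean}
\sum_{|x|=n}\E[e^{\beta S(x)};\,\cC_n]\ge\ell^{-1/4}\quad\text{for all multiples $n$ of $M$ in }[M,\ell].
\end{equation}
Suppose this fails for some $n$. Split each path of $Nn$ steps from the origin into $N$ legs of $n$ steps. Call a leg \emph{dirty} if the translate of $\cC_n$ to its starting point fails. Give a leg from $y$ to $y'$ the factor $e^{\beta(G(y,y')-b\cdot(y'-y))}$, multiplied by $\ell^{-d}$ if the leg is dirty. Sum the product of these factors over all sequences of endpoints. By \eqref{ECrit} and independence, the sum has mean at most $(2\ell^{-1/4})^N$. By Borel--Cantelli, a.s.\ for large $N$ every such path satisfies
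\begin{equation}\label{EDirty}
\beta S(\pi)\le N\log(4\ell^{-1/4})+d\log\ell\cdot\#\{\text{dirty legs}\}.
\end{equation}

Tile $\Z^d$ by cubes of side $\ell$. There are at most $2^{dN}$ possibilities for the sequence of cubes in which the legs start. Given this sequence, the $i$th leg can be dirty only if a fixed cube of side $2\ell$ contains a rich site on one of the levels $(i-1)n+\{0,M,\dots,n-M\}$. These events are independent over $i$, and each has probability at most $(2\ell)^dp\le2^d/\ell$. So the probability that some path has more than $N/(8d)$ dirty legs is at most $2^{(d+1)N}(2^d/\ell)^{N/(8d)}$. This is summable in $N$ for large $\ell$. Then \eqref{EDirty} gives $\alpha<0$, a contradiction. This proves \eqref{EClean}.

\emph{Step 3: use the first rich site.} Let $\tau$ be the first level in $M\Z_{\ge0}$ on which $\Z^d_{\ge0}$ has a rich site. If $M\le\tau\le\ell$, let $\Xi$ be the maximum of $e^{\beta(S(x)+t)}$ over the rich sites $x\in\Z^d_{\ge0}$ of level $\tau$. Otherwise let $\Xi=0$.

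Divide the sites of a level $n\le\ell$ into $(M+1)^{d-1}$ classes according to $\bar x$ modulo $M+1$. Sites in one class are rich independently of each other and of the levels up to $n$. By \eqref{Ep}, a given site is the only rich one in its class with probability at least $p/2$. Average over the classes, sum over $n$, and use \eqref{EClean}:
\[
\E[\Xi]\ge\Bigl\lfloor\frac\ell M\Bigr\rfloor\frac{pe^{\beta t}\,\ell^{-1/4}}{2(M+1)^{d-1}}.
\]
By \eqref{Ep}, this exceeds $1$ for large $j$.

If $\Xi>0$, there is a path from the origin to level $\tau+M\le2\ell$ with $e^{\beta S(\pi)}\ge\Xi$. Both $\tau$ and this path are determined by the levels up to $\tau+M$. We may therefore repeat the construction from its endpoint with fresh weights. After $k$ rounds,
\[
\E[\Xi]^k\le\sum_{n\le2k\ell}z_n(\beta)\le(2k\ell+1)^d,
\]
which is false for large $k$.
\end{proof}

\subsection{Words, detours and cuts}\label{SWords}

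Fix $\zeta=(a,\lambda)\in\cD$. Choose $b$ as in \eqref{EfF} with $\lambda b_d=F(\zeta)$, so that $f(\lambda)=0$. Proposition \ref{PStrict} gives $\alpha<0$. Lemma \ref{LSmall} and convexity then give $f(\lambda/2)<0$. Thus, for some $\kappa>0$,
\begin{equation}\label{EKey}
1\le z_n(\lambda)\le e^{o(n)},\qquad z_n(\lambda/2)\le Ce^{-\kappa n}.
\end{equation}
Paths along the axes show that $\alpha\ge\E[\w]-b_i$. Also, if all scores were negative, we would have $z_n(\lambda)\le z_n(\lambda/2)$, contrary to \eqref{EKey}. Hence
\begin{equation}\label{Eb}
\E[\w]<\min_ib_i<\w^*.
\end{equation}

A \emph{word} $w$ of length $|w|=n\ge1$ is a sequence of $n$ pairs (step, weight). It determines a path $\pi$ from the origin together with the weights on $\pi$. We write $x(w)$ for its endpoint, $W(w)$ for its weight and $S(w)$ for its score. Let $S_t$ be the score of the first $t$ steps, and let $Y(w)=(\bar x(w),W(w))$. Concatenation is written $ww'$. Let $\fm$ be the measure on words that counts the step sequences and gives the weights independent laws $\nu$.

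Given $w$, place i.i.d.\ weights on the sites off $\pi$. A \emph{detour on $[s,t]$} is a path from $\pi_s$ to $\pi_t$, with $t\ge s+2$, whose interior sites avoid $\pi$. It \emph{wins} if its weight is at least that of $(\pi_s,\dots,\pi_t)$. Define
\[
q(w)=\P\{\text{no detour wins}\},\qquad Q(\dd w)=e^{\lambda S(w)}q(w)\,\fm(\dd w).
\]
A path is the unique geodesic to its endpoint exactly when no detour wins. Since $\lambda S(w)=\zeta\cdot Y(w)-|w|F(\zeta)$, it follows that for measurable $\phi\ge0$,
\begin{equation}\label{EQ}
\int_{\{x(w)=x\}}\phi\,\dd Q=e^{-|x|F(\zeta)}\,\E\bigl[e^{a\cdot\bar x+\lambda G(x)}\phi(\text{word of the geodesic to }x)\bigr].
\end{equation}
In particular, $Q\{|w|=n\}=z_n(\lambda)$.

A time $0<u<|w|$ is a \emph{cut} of $w$ if $S_s<S_u<S_t$ for all $s<u<t$.

\begin{lem}\label{LCross}
Let $u$ be a cut of a word, and let $s<u<t$.
\begin{enumerate}[\normalfont (a)]
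\item Some detour on $[s,t]$ wins with probability at most $Ce^{-\kappa(t-s)}$.
\item No detour on $[s,t]$ wins if all the weights off $\pi$ in the box spanned by $\pi_s$ and $\pi_t$ are at most $\E[\w]$.
\end{enumerate}
Moreover, there is $c_0>0$ such that
\begin{equation}\label{Eq}
c_0\,q(w)q(w')\le q(ww')\le q(w)q(w').
\end{equation}
Here the upper bound holds for all words, and the lower bound holds if $|w|$ is a cut of $ww'$.
\end{lem}

\begin{proof}
We have $S_{t-1}>S_s$, because $s<u\le t-1$. A winning detour, stopped one step before its end, therefore has score at least $-\max_{i,j}|b_i-b_j|$. Markov's inequality and the second bound in \eqref{EKey} give (a). By \eqref{Eb}, the weights at $\pi_{s+1},\dots,\pi_{t-1}$ sum to more than $(t-s-1)\E[\w]$. This gives (b).

Detours within $w$ and detours within $w'$ use disjoint levels, which gives the upper bound in \eqref{Eq}. Let $p_{s,t}$ be the probability in (a), for $u=|w|$. The events that no detour on $[s,t]$ wins are decreasing. By the Harris inequality \cite{Har},
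\[
q(ww')\ge q(w)q(w')\prod_{s<u<t}(1-p_{s,t}).
\]
The product is bounded below uniformly, by (a) for large $t-s$ and by (b) for the finitely many remaining pairs.
\end{proof}

\subsection{Words without cuts}

\begin{lem}\label{LGap}
Let $\cN_n$ be the set of words of length $n$ with no cut. Then $Q(\cN_n)\le Ce^{-cn}$.
\end{lem}

The second step of the proof is a counting argument in the manner of Kesten's pattern theorem \cite{Kes}.

\begin{proof}
Call an integer interval $[s,t]$ with $s<t$ a \emph{backtrack} if $S_t\le S_s$. An interior time fails to be a cut exactly when it lies in a backtrack. By \eqref{EKey},
\begin{equation}\label{EBack}
Q\{|w|=\ell,\ S(w)\le0\}\le z_\ell(\lambda/2)\le Ce^{-\kappa\ell}.
\end{equation}
Call a backtrack \emph{long} if its length is at least $\ell_0$, a constant chosen below. Let $V\subset[0,n]$ be the union of the long backtracks, viewed as real intervals.

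\emph{Step 1: long backtracks are sparse.} If $V$ has measure at least $n/10$, Lemma \ref{LCover} gives long backtracks with disjoint interiors and total length at least $n/20$. Break the word at their endpoints and apply the upper bound in \eqref{Eq}. Bound the backtracks by \eqref{EBack}, and each remaining piece of length $\ell\ge0$ by $z_\ell(\lambda)\le Ce^{\kappa\ell/100}$. Summing over the possible families of intervals, the mass of such words is at most
\[
Ce^{\kappa n/100}e^{-\kappa n/40}\Bigl(1+C\sum_{\ell\ge\ell_0}e^{-\kappa\ell/2}\Bigr)^n.
\]
Fix $\ell_0$ so large that this decays exponentially in $n$.

\emph{Step 2: short backtracks can be deleted.} Let $\cN_n'$ be the set of $w\in\cN_n$ for which $V$ has measure less than $n/10$. Each component of $V$ has length at least $\ell_0$, so at most $4n/10$ integers lie within distance $\ell_0$ of $V$. For large $n$ we can thus select, by a fixed rule, a set $T(w)$ of $N=\lfloor n/(6\ell_0)\rfloor$ times in $[2\ell_0,n-2\ell_0]$. We require them to be at least $3\ell_0$ apart and more than $\ell_0$ away from $V$.

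For $t\in T(w)$, let $t^-$ be the first maximizer of $S$ on $[0,t]$, and let $t^+$ be the last minimizer of $S$ on $[t,n]$. As $t$ is not a cut, $t^-<t^+$. So $[t^-,t^+]$ is a backtrack containing $t$, and it lies in $(t-\ell_0,t+\ell_0)$.

For $B\subset T(w)$ with $j$ elements, let $w_B$ be obtained from $w$ by deleting the pieces $[t^-,t^+]$, $t\in B$. The deleted pieces have nonpositive scores. By the choice of $t^\pm$, each of the $j$ junctions is therefore a cut of $w_B$. On the other hand, consider an interior time at distance at least $2\ell_0$ from $B$. It lies in a backtrack of $w$. That backtrack cannot meet a deleted piece, since it would then be long and come within $\ell_0$ of $B$. So it survives in $w_B$. Hence $w_B$ has at most $4\ell_0j$ cuts.

By both bounds in \eqref{Eq}, the density $\dd Q/\dd\fm$ at $w$ is at most $c_0^{-j}$ times the product of the densities at $w_B$ and at the deleted pieces. The pair $(w,B)$ can be recovered from $w_B$, the set of junctions, and the deleted pieces. This correspondence only rearranges coordinates, so it preserves $\fm$. There are at most $2^{4\ell_0j}$ choices for the junctions, and by \eqref{EBack} each deleted piece contributes a bounded mass. Therefore
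\[
\binom Nj\,Q(\cN_n')\le C^j\sum_{k\le n}z_k(\lambda)\le C^je^{o(n)}.
\]
Take $j=\lfloor\epsilon n\rfloor$, with $\epsilon$ so small that $N/j\ge eC$. Since $\binom Nj\ge(N/j)^j$, we get $Q(\cN_n')\le e^{-\epsilon n+o(n)}$.
\end{proof}

\subsection{Loss of memory}

Call a word \emph{high} if its final score exceeds all earlier ones, and \emph{positive} if $S_t>0$ for all $t\ge1$. The junction of $ww'$ is a cut exactly when $w$ is high and $w'$ is positive. In that case, the other cuts of $ww'$ are those of $w$ and those of $w'$.

A \emph{letter} is a word with no cut. A word with $k$ cuts splits uniquely into letters $\sigma_0\cdots\sigma_k$, where all but the last are high and all but the first are positive. Conversely, any such concatenation has exactly these $k$ cuts. Let $\cA$ be the set of letters that are both high and positive. From now on we discard letters with $q=0$. By \eqref{Eq}, this removes exactly the words with $q=0$.

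When the junction of $ww'$ is a cut, put
\[
\chi(w\mid w')=\frac{q(ww')}{q(w)q(w')}\in[c_0,1].
\]

\begin{lem}\label{LMix}
There are $C_1,c_1>0$ such that, if both junctions of $ww'w''$ are cuts and $w'$ consists of $j$ letters, then
\[
|\chi(w\mid w'w'')-\chi(w\mid w')|\le C_1e^{-c_1j}.
\]
\end{lem}

We exchange parts of two independent environments, as in disagreement percolation \cite{vdB}.

\begin{proof}
Let $\pi$ be the path of $ww'w''$. Fix a large integer $m$ and mark every $m$th cut inside $w'$. This gives $k\ge j/m-2$ marked times, at least $m$ apart. They divide the levels into slabs, each marked level being the top of its slab. Take two independent copies $\w^1,\w^2$ of the weights off $\pi$. A \emph{mixture} is an environment that agrees on each slab with one of the two copies. Call $[s,t]$ \emph{active} if some detour on $[s,t]$ wins in some mixture. Let $\cG$ be the event that some marked time is interior to no active interval.

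We first show that $\P(\cG^c)\le Ce^{-ck}$. Each mixture is i.i.d., and $(s,t)$ meets at most $(t-s)/m+2$ slabs. So for large $m$, Lemma \ref{LCross}(a) shows that an interval with a marked interior time is active with probability at most $Ce^{-\kappa(t-s)/2}$. Lemma \ref{LCross}(b) and the Harris inequality then show that each marked time is interior to no active interval with probability at least some $\delta>0$. Neither $C$ nor $\delta$ depends on $m$.

Intervals with disjoint interiors are active independently. Hence, outside an event of probability $e^{-ck}$, at least $\delta k/2$ marked times are interior to no active interval of length at most $m/2$. On $\cG^c$, these times are covered by longer active intervals. By Lemma \ref{LCover}, a disjoint family of such intervals covers at least $\delta k/4$ marked times. An interval of length $\ell>m/2$ contains at most $3\ell/m$ marked times, so the family has total length at least $\delta km/12$. The probability that such a family exists is at most
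\[
e^{-\kappa\delta km/48}\Bigl(1+C\sum_{\ell>m/2}\ell e^{-\kappa\ell/4}\Bigr)^k.
\]
This is at most $e^{-k}$ once $m$ is fixed large enough, which proves the bound on $\P(\cG^c)$.

For a subword $v$, let $D_v$ be the event that no detour within $v$ wins. Consider the events
\[
E=\{\w^1\in D_{ww'w''},\ \w^2\in D_{w'}\},\qquad E'=\{\w^1\in D_{ww'},\ \w^2\in D_{w'w''}\}.
\]
On $\cG$, let $u$ be the first marked time that is interior to no active interval, and exchange $\w^1$ and $\w^2$ above level $u$. This leaves the set of mixtures, and hence $u$, unchanged. So it is a measure-preserving involution of $\cG$. Detours across $u$ lose in every mixture, and every other detour lies on one side of $u$. The involution therefore maps $E\cap\cG$ onto $E'\cap\cG$.

The events $E$, $E'$ and $\cG$ are decreasing. By the Harris inequality,
\[
\P(\cG)\P(E)\le\P(E\cap\cG)=\P(E'\cap\cG)\le\P(E'),
\]
and the same holds with $E$ and $E'$ interchanged. Since $\P(E)/\P(E')=\chi(w\mid w'w'')/\chi(w\mid w')$ and $\chi\le1$, the lemma follows.
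\end{proof}

\subsection{The renewal representation}\label{SRen}

For measures on words, let $*$ denote the image of the product measure under concatenation. Let $\|w\|$ be $|w|$ plus the sum of the absolute values of the weights of $w$.

\begin{prop}\label{PRen}
There are finite nonnegative measures $L,\Pi,R,N$ on words such that
\begin{equation}\label{ERen}
Q=N+\sum_{k\ge0}L*\Pi^{*k}*R,
\end{equation}
and $e^{c\|w\|}$ is integrable with respect to each of them. The measures $L$ and $R$ are nonzero. The measure $\Pi$ is a probability measure carried by words of positive score, and $\Pi\ge c_0Q$ on $\cA$.
\end{prop}

The passage from loss of memory to exact independence is that of \cite{CFF}, which was brought into Ornstein--Zernike theory in \cite{OV}.

\begin{proof}
For a high letter $\sigma$ and $\sigma_1,\sigma_2,\ldots\in\cA$, define $\chi_0=c_0$ and
\[
\chi_\ell(\sigma\mid\sigma_1\cdots\sigma_\ell)=\max\bigl\{\chi_{\ell-1}(\sigma\mid\sigma_1\cdots\sigma_{\ell-1}),\ \chi(\sigma\mid\sigma_1\cdots\sigma_\ell)-C_1e^{-c_1\ell}\bigr\}.
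\]
By Lemma \ref{LMix}, for every positive or empty continuation $w''$ and $\ell\ge1$,
\begin{equation}\label{EChi}
0\le\chi(\sigma\mid\sigma_1\cdots\sigma_\ell w'')-\chi_\ell(\sigma\mid\sigma_1\cdots\sigma_\ell)\le2C_1e^{-c_1\ell}.
\end{equation}
Put $\Delta_0=c_0$ and $\Delta_\ell=\chi_\ell-\chi_{\ell-1}\ge0$. For a word with letters $\sigma_0,\dots,\sigma_k$,
\begin{equation}\label{EProd}
q(\sigma_0\cdots\sigma_k)=\prod_{j=0}^kq(\sigma_j)\prod_{j=0}^{k-1}\chi(\sigma_j\mid\sigma_{j+1}\cdots\sigma_k).
\end{equation}
Write the $j$th factor of the last product as a sum of nonnegative terms indexed by $\ell_j\in\{0,\dots,k-j\}$. For $\ell_j<k-j$ the term is $\Delta_{\ell_j}$, and for $\ell_j=k-j$ it is the remainder $\chi-\chi_{k-j-1}$. In either case, the term depends only on $\sigma_j,\dots,\sigma_{j+\ell_j}$.

Expand the product. Call the boundary between $\sigma_{i-1}$ and $\sigma_i$ \emph{free} if $j+\ell_j<i$ for all $j<i$. The free boundaries divide the letters into blocks, and each term of the expansion factorizes over the blocks. For a given block, sum over the values of its variables $\ell_j$ that keep within the block and leave no free boundary inside it. Multiply the result by $\prod q(\sigma_j)\,e^{\lambda S}\fm$, with the product taken over the block. This defines $L$, $\Pi$ and $R$ for first, intermediate and last blocks. The terms with no free boundary, including the words with no cut, make up $N$. This proves \eqref{ERen}. Blocks of one letter show that $L,\Pi\ge c_0Q$ and $R\ge Q$ on $\cA$. By \eqref{Eb}, $\cA$ contains one-step words of positive $Q$-mass, so $L$ and $R$ are nonzero. Intermediate blocks consist of letters from $\cA$ and have positive score.

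We turn to the moments. Regard a block with $k+1$ letters as a word in its own right, and normalize each of its factors $\chi$ in \eqref{EProd} to have sum $1$. The $\ell_j$ become independent random variables. By \eqref{EChi}, they satisfy $\P\{\ell_j\ge i\}\le\min\{1-c_0,Ce^{-ci}\}$ for $i\ge1$. The density of $R$ or $N$ with respect to $Q$ is the probability that no boundary is free. The densities of $L$ and $\Pi$ are at most this probability, because $\Delta_{k-j}\le\chi-\chi_{k-j-1}$. By Lemma \ref{LLinks}, all four densities are at most $Ce^{-ck}$.

By \eqref{Eq} and Lemma \ref{LGap}, the $Q$-mass of the words of length $n$ with $k+1$ letters is at most $C^{k+1}e^{-cn}$. It is also at most $z_n(\lambda)=e^{o(n)}$. Use the first bound for $k\le\epsilon n$ and the second for $k>\epsilon n$, with $\epsilon$ small. It follows that each of the four measures gives mass at most $Ce^{-cn}$ to the words of length $n$. As $q\le1$, we have $\int_{|w|=n}e^{\theta\|w\|}\dd Q\le C^n$ for some $\theta>0$. H\"older's inequality now gives the exponential moments.

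Finally, $\sum_nz_n(\lambda)s^n$ has radius of convergence $1$ by \eqref{EKey}. In view of \eqref{ERen} and the exponential moments, the radius would exceed $1$ if $\Pi$ had mass less than $1$, and would be less than $1$ if $\Pi$ had mass greater than $1$.
\end{proof}

\subsection{Analyticity}

For $M\in\{L,\Pi,R,N\}$, let $\wh M(\theta,s)=\int e^{\theta\cdot Y(w)}s^{|w|}M(\dd w)$. These functions are analytic in $(\theta,s)\in\mathbb C^d\times\mathbb C$ for $|\operatorname{Re}\theta|<c$ and $|s|<1+c$. For small $|s|$, \eqref{EQ} and \eqref{ERen} give
\begin{equation}\label{EGen}
\sum_{n\ge1}s^ne^{-nF(\zeta)}Z_n(\zeta+\theta)=\wh N+\frac{\wh L\,\wh R}{1-\wh\Pi}.
\end{equation}

\begin{lem}\label{LAper}
If $\tau\in[-\pi,\pi]^{d-1}\times\R$, $|s|\le1$ and $\wh\Pi(\mathrm i\tau,s)=1$, then $\tau=0$ and $s=1$. Moreover, each step $e_j$ occurs in a set of words of positive $\Pi$-mass.
\end{lem}

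\begin{proof}
By \eqref{Eb}, there are an index $i$ and a number $v$ with $\E[\w]<b_i<v<\w^*$. The one-step words with step $e_i$ and weight above $v$ lie in $\cA$ and have $q=1$. For $j\ne i$, consider words with $m$ steps $e_i$, then one step $e_j$, then $m$ steps $e_i$, and all weights above $v$. For large $m$ these words are high and positive, so their letters lie in $\cA$. These letters have $q>0$, since no detour wins when the nearby weights are below $v$. Hence $\Pi$ charges words with endpoint $e_j+m_je_i$, for some integer $m_j$.

If $\wh\Pi(\mathrm i\tau,s)=1$, then $s=e^{\mathrm iu}$ for some real $u$, and $\tau\cdot Y(w)+u|w|\in2\pi\Z$ for $\Pi$-a.e.\ $w$. The one-step words force $\tau_d=0$, because $\nu$ has no atoms. So the linear form $\bar\tau\cdot\bar x+u(x_1+\dots+x_d)$ takes values in $2\pi\Z$ at $e_i$ and at each $e_j+m_je_i$, and therefore on all of $\Z^d$. This gives $s=1$ and $\bar\tau=0$.
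\end{proof}

\begin{proof}[Proof of Theorem \ref{TRate}]
(a) By Lemma \ref{LAper}, the only zero of $1-\wh\Pi(0,\cdot)$ in the closed unit disk is $s=1$, and it is simple. So for small complex $\theta$, the function $1-\wh\Pi(\theta,\cdot)$ has exactly one zero $s(\theta)$ in a fixed disk of radius greater than $1$. This zero is analytic in $\theta$. Cauchy's formula applied to \eqref{EGen} gives
\begin{equation}\label{EPole}
e^{-nF(\zeta)}Z_n(\zeta+\theta)=\frac{\wh L\,\wh R}{s\,\partial_s\wh\Pi}\bigg|_{(\theta,s(\theta))}s(\theta)^{-n}+O(e^{-cn}),
\end{equation}
uniformly for small $\theta$. Thus $F(\zeta+\theta)=F(\zeta)-\log s(\theta)$, and $A(\zeta+\theta)$ is the prefactor in \eqref{EPole}. Both are analytic, and $A\ge1$ because $Z_n\ge e^{nF}$. Differentiating $\wh\Pi(\theta,s(\theta))=1$ yields
\begin{equation}\label{EDer}
\nabla F(\zeta)=\frac{\int Y\dd\Pi}{\int|w|\,\dd\Pi},\qquad\Sigma(\zeta)=\frac{\int(Y-|w|\nabla F(\zeta))^{\otimes2}\,\dd\Pi}{\int|w|\,\dd\Pi}.
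\end{equation}
If $\tau\ne0$ were a null vector of $\Sigma(\zeta)$, then $\wh\Pi(\mathrm i\epsilon\tau,e^{-\mathrm i\epsilon\tau\cdot\nabla F(\zeta)})=1$ for all real $\epsilon$. Lemma \ref{LAper} excludes this.

(b) By (a), $\nabla F$ is an analytic diffeomorphism onto its image. Write $\nabla F(\zeta)=(\bar\xi,\rho)$ with $\sum_i\xi_i=1$. By \eqref{EDer} and Lemma \ref{LAper}, $\xi\in\cU$ and $\rho<\w^*$. Since $\Pi$ is carried by words of positive score and $\alpha<0$, we have $\rho>b\cdot\xi>g(\xi)$. So the image lies in $\cR$.

Conversely, let $(\bar\xi,\rho)\in\cR$, and put $\Phi(a,\lambda)=a\cdot\bar\xi+\lambda\rho-F(a,\lambda)$. By \eqref{EFBnd},
\begin{equation}\label{ECoer}
\Phi(a,\lambda)\le-c|a|+\lambda\rho-\psi(\lambda),
\end{equation}
with $c>0$ depending on $\xi$. Now let $b$ be a supergradient of $g$ at $\xi$, so that $b\cdot\xi=g(\xi)$ and $\alpha=0$. With $a$ as in \eqref{EfF}, Lemma \ref{LSmall} gives $\Phi(a,\lambda)=\lambda(\rho-g(\xi))-o(\lambda)$, which is positive for small $\lambda$. By \eqref{ECoer} and \eqref{ESteep}, $\Phi$ attains its positive supremum in $\cD$, and there $\nabla F=(\bar\xi,\rho)$. So the image is $\cR$. On $\cR$, the function $I$ is the Legendre transform of $F$, and the remaining claims follow.

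(c) The bound $f(\lambda)\ge\lambda\alpha$ gives $F(a,\lambda)\ge a\cdot\bar\xi+\lambda g(\xi)$. So $I(\xi,\rho)=0$ for $\rho\le g(\xi)$. The same bound and \eqref{EFBnd} give $g(\xi)<\w^*$, because $\nu$ has no atoms. For $\rho\in(g(\xi),\w^*)$, the derivative $\partial_\rho I(\xi,\rho)$ is the coordinate $\lambda$ of $(a,\lambda)=(\nabla F)^{-1}(\bar\xi,\rho)$. As $\rho\downarrow g(\xi)$, this $\lambda$ decreases, and $a$ stays bounded by \eqref{ECoer}. If $\lambda$ had a positive limit, some point of $\cD$ would have gradient $(\bar\xi,g(\xi))\notin\cR$. Hence the derivative tends to $0$. The finite convex function $I(\xi,\cdot)$ is continuous at $g(\xi)$, so (c) follows.
\end{proof}

\section{Proofs of Theorems \ref{TTail} and \ref{TBridge}}

Fix $\zeta\in\cD$, keep the objects of Section \ref{SRate}, and write $\Sigma=\Sigma(\zeta)$. For real $\zeta'=(a',\lambda')$ near $\zeta$, multiply each of $Q,L,\Pi,R,N$ by
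\[
\exp\{(\zeta'-\zeta)\cdot Y(w)-(F(\zeta')-F(\zeta))|w|\},
\]
and mark the result with a prime. Then \eqref{EQ} holds for $Q'$ with $\zeta'$ in place of $\zeta$, and \eqref{ERen} and \eqref{EDer} hold for the primed measures. Also $\Pi'$ is a probability measure, and the exponential moments are uniform in $\zeta'$. Let $|L|$ denote the total mass of $L$, and put $U'=\sum_{k\ge0}\Pi'^{*k}*R'$.

\begin{lem}\label{LLLT}
Let $h:\R\to\R$ have finitely many discontinuities and satisfy $|h(y)|\le Ce^{-c|y|}$. As $n\to\infty$ and $\zeta'\to\zeta$, uniformly in $|x|=n$ and $r\in\R$,
\[
n^{d/2}\int_{\{x(w)=x\}}h(W(w)-r)\,Q'(\dd w)=A(\zeta)\,p_\Sigma\biggl(\frac{(\bar x,r)-n\nabla F(\zeta')}{\sqrt n}\biggr)\int h+o(1).
\]
The same holds with $U'$ in place of $Q'$ and $A(\zeta)/|L|$ in place of $A(\zeta)$.
\end{lem}

\begin{proof}
Let $\varphi_n(\tau)=\int_{|w|=n}e^{\mathrm i\tau\cdot Y}\dd Q'=e^{-nF(\zeta')}Z_n(\zeta'+\mathrm i\tau)$. For $|\tau|\le\delta$ with $\delta$ small, \eqref{EPole} gives
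\[
\varphi_n(\tau)=A(\zeta'+\mathrm i\tau)\,e^{n(F(\zeta'+\mathrm i\tau)-F(\zeta'))}+O(e^{-cn}).
\]
The real part of the exponent is at most $-cn|\tau|^2$. Next let $\tau$ range over a compact subset of $[-\pi,\pi]^{d-1}\times\R$ that excludes $0$. By Lemma \ref{LAper}, the right side of \eqref{EGen} at $\theta=\zeta'-\zeta+\mathrm i\tau$ has no pole in a fixed disk of radius greater than $1$, provided $\zeta'$ is close to $\zeta$. So $\varphi_n(\tau)=O(e^{-cn})$ on that set.

Fourier inversion and the substitution $\tau\mapsto\tau/\sqrt n$ now prove the claim for continuous integrable $h$ with compactly supported Fourier transform. The extension is the usual one in Stone's local limit theorem \cite{Sto}. A compactly supported Riemann integrable function lies between two functions of that kind with nearly equal integrals. A majorant of $\one_{[0,1]}$ of that kind bounds the contribution of every unit interval by a constant, and this controls the tails of $h$.

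For $U'$ the argument is the same, with the generating function $\wh R/(1-\wh\Pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TTail}]
(a) By compactness and the continuity of $A$ and $\Sigma$, it suffices to treat a sequence along which $\zeta'=(\nabla F)^{-1}((\bar x,r)/n)$ converges to some $\zeta\in\cD$. We have $I(x,r)=\zeta'\cdot(\bar x,r)-nF(\zeta')$. With $h'(y)=e^{-\lambda'y}\one_{\{y\ge0\}}$, \eqref{EQ} gives
\begin{equation}\label{ETilt}
\P\{G(x)\ge r\}=e^{-I(x,r)}\int_{\{x(w)=x\}}h'(W(w)-r)\,Q'(\dd w).
\end{equation}
Bracket $\lambda'$ between $\lambda-\epsilon$ and $\lambda+\epsilon$ and apply Lemma \ref{LLLT}. The integral is asymptotic to $n^{-d/2}A(\zeta)p_\Sigma(0)/\lambda$, as claimed.

(b) By \eqref{ECoer} and Theorem \ref{TRate}(a), the equation for $a$ has a unique solution, which depends continuously on $x/n$. Let $\zeta'$ be the resulting point. Then \eqref{EQ} gives $\E[e^{\lambda G(x)}]=e^{nF(\zeta')-a'\cdot\bar x}Q'\{x(w)=x\}$. Invert $\varphi_n(\bar\tau,0)$ over $[-\pi,\pi]^{d-1}$, using the estimates in the proof of Lemma \ref{LLLT}.
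\end{proof}

\begin{proof}[Proof of Theorem \ref{TBridge}]
Let $\zeta'$ and $h'$ be as in \eqref{ETilt}. The conditional law of the word of the geodesic is the measure in that integral, divided by its mass, which has order $n^{-d/2}$. Decompose $Q'$ into blocks by \eqref{ERen}. The measure $\sum_k\Pi'^{*k}$ gives mass at most $1$ to each length. So the term $N'$ and the sequences containing a block with $\|\cdot\|>n^{1/4}$ have total mass $O(ne^{-cn^{1/4}})$. We discard them.

Fix $t_0\in(0,1)$. Let $\P'$ be the law of an infinite word made of one block with law $L'/|L'|$ followed by i.i.d.\ blocks with law $\Pi'$. By \eqref{EDer}, $Y-|w|\nabla F(\zeta')$ is centered under $\Pi'$. Donsker's theorem and the law of large numbers for the block lengths show that, under $\P'$, the process $X_n$ converges on $[0,t_0]$ to a Brownian motion with covariance $\Sigma$.

Stop the word at the end of the first block that reaches length $t_0n$. In \eqref{ERen}, the part up to that point has measure $|L'|\,\P'$, and the rest has measure $U'$. Apply Lemma \ref{LLLT} to the rest and divide by the total mass. For bounded continuous $\Psi$ on $C([0,t_0],\R^d)$ and $\phi$ on $\R$, this gives
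\[
\E\bigl[\Psi(X_n)\,\phi(G(x)-r)\bigm|G(x)\ge r\bigr]=\E'\biggl[\Psi(X_n)\frac{p_{(1-t_0)\Sigma}(X_n(t_0))}{p_\Sigma(0)}\biggr]\int_0^\infty\phi(y)\lambda e^{-\lambda y}\,\dd y+o(1).
\]
The ratio of Gaussian densities is the density of the bridge with respect to Brownian motion on $[0,t_0]$. This proves the joint convergence on $[0,t_0]$. Reading the blocks from the other end, with the roles of $L$ and $R$ exchanged, gives tightness on $[1-t_0,1]$. As $t_0$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{TMod}}

Let $J(x,r)=-\log\P\{G(x)\ge r\}$. Concatenation of paths gives
\[
J(x+x',r+r')\le J(x,r)+J(x',r')\qquad\text{and}\qquad\E[e^{\lambda G(x)}]^k\le e^{-ka\cdot\bar x}Z_{k|x|}(a,\lambda).
\]
Letting $k\to\infty$ in the second bound and applying Markov's inequality proves $J\ge I$, which is the upper bound of the theorem.

For the lower bound, fix $\rho_2\in(\rho_1,\w^*)$. By \eqref{ESteep}, there is $\lambda_2\in(0,\lambda_c)$ such that $\psi(\lambda)>\lambda\rho_2$ for all $\lambda>\lambda_2$. Fix $\lambda_1\in(\lambda_2,\lambda_c)$. Define $\wt I$ by restricting the supremum in \eqref{EI} to $\lambda\le\lambda_1$, and let
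\[
\wt J(x,r)=\inf_{r'\le r}\{J(x,r')+\lambda_1(r-r')\}.
\]
The function $\wt I$ is convex and homogeneous, and $\wt I\le J$. The function $\wt J$ is subadditive, $\wt J\le J$, and $\wt J(x,r+u)\le\wt J(x,r)+\lambda_1u^+$.

\begin{lem}\label{LHull}
Let $m\ge1$, let $y\in\R^d_{\ge0}$ with $|y|=m$, and let $s\in\R$. There are $d+2$ points $(x^i,r_i)\in\Z^d_{\ge0}\times\R$ with $|x^i|=m$, a probability vector $(\theta_i)$, and $u\in\R$ such that
\[
y=\sum_i\theta_ix^i,\qquad s=\sum_i\theta_ir_i+u,\qquad\sum_i\theta_iJ(x^i,r_i)+\lambda_1u^+\le\wt I(y,s)+C\log(m+1).
\]
\end{lem}

\begin{proof}
Let $|x|=m$ and $\lambda\in(0,\lambda_1]$. For a large constant $C_2$, we have $\P\{G(x)\ge-C_2m\}\ge1/2$. For a fixed $\lambda_3\in(\lambda_1,\lambda_c)$, we also have $\P\{G(x)\ge r\}\le e^{Cm-\lambda_3r}$. Split the integral $\E[e^{\lambda G(x)}]=\int\lambda e^{\lambda r}\P\{G(x)\ge r\}\dd r$ at $-C_2m$ and at $C_3m$, with $C_3$ large. The two outer parts are at most $Ce^{-\lambda C_2m}$, so
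\[
\E[e^{\lambda G(x)}]\le Cm\max_{-C_2m\le r\le C_3m}e^{\lambda r-J(x,r)}.
\]
The same bound is trivial for $\lambda=0$. Comparison with $r=-C_2m$ shows that $J(x,r)\le C_4m$ at a maximizer. Let $K$ be the compact set of triples $(\bar x,r,v)$ with $|x|=m$, $-C_2m\le r\le C_3m$ and $J(x,r)\le v\le C_4m$. Since $Z_m\ge e^{mF}$,
\begin{equation}\label{ESupp}
mF(a,\lambda)\le\max_K\{a\cdot\bar x+\lambda r-v\}+C_5\log(m+1)\quad\text{for }a\in\R^{d-1},\ \lambda\in[0,\lambda_1].
\end{equation}

The set $K'=\operatorname{conv}K+\{(0,u,v):v\ge\lambda_1u^+\}$ is closed and convex. We claim that it contains the point $(\bar y,s,\wt I(y,s)+C_5\log(m+1))$. If not, some linear form $a\cdot\bar x+\lambda r-kv$ is larger at this point than its supremum over $K'$. Finiteness of the supremum requires $k\ge0$ and $0\le\lambda\le k\lambda_1$. The case $k=0$ is impossible, because $y$ lies in the convex hull of the lattice points of level $m$ in $\Z^d_{\ge0}$. So we may take $k=1$. Then \eqref{ESupp} gives $a\cdot\bar y+\lambda s-mF(a,\lambda)>\wt I(y,s)$, contrary to the definition of $\wt I$. This proves the claim, and Carath\'eodory's theorem in $\R^{d+1}$ completes the proof.
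\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{TMod}]
Let $\mathcal E_n$ be the supremum of $\wt J(x,r)-\wt I(x,r)$ over $|x|\le n$ and $r\in\R$. It is finite for each $n$. Indeed, for $|x|\le n$ we have $\wt J(x,r)\le\lambda_1r^++C_n$ and $\wt I(x,r)\ge\lambda_1r^+-C_n$.

Let $|x|=n\ge2d+4$. Put $m=\lfloor n/(2d+4)\rfloor$ and $T=n/m\le4d+8$, and apply Lemma \ref{LHull} to $(y,s)=(x,r)/T$. Write $T\theta_i=k_i+\epsilon_i$, with $k_i$ an integer and $\epsilon_i\in[0,1)$. Set
\[
(x',r')=\sum_i\epsilon_i(x^i,r_i).
\]
Then $x'=x-\sum_ik_ix^i$ lies in $\Z^d_{\ge0}$, and $|x'|\le(d+2)m\le n/2$. By convexity and homogeneity, $\wt I(x',r')\le\sum_i\epsilon_iJ(x^i,r_i)$. Subadditivity now gives
\begin{align*}
\wt J(x,r)&\le\sum_ik_iJ(x^i,r_i)+\wt J(x',r')+\lambda_1Tu^+\\
&\le T\Bigl(\sum_i\theta_iJ(x^i,r_i)+\lambda_1u^+\Bigr)+\mathcal E_{\lfloor n/2\rfloor}\le\wt I(x,r)+C\log n+\mathcal E_{\lfloor n/2\rfloor}.
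\end{align*}
By iteration, $\mathcal E_n\le C\log^2n$ for $n\ge2$.

It remains to pass from $\wt J$ to $J$. Let $|x|=n$. For $r\le\rho_2n$, \eqref{EFBnd} shows that the expression in \eqref{EI} is negative when $\lambda>\lambda_2$. So on $(-\infty,\rho_2n]$, the function $I(x,\cdot)$ equals $\wt I(x,\cdot)$ and is $\lambda_2$-Lipschitz. Let $r\le\rho_1n$ and $r''=r+B\log^2n$, with a constant $B$ chosen below. For large $n$ we have $r''\le\rho_2n$, and there is $r'\le r''$ with
\begin{equation}\label{ELast}
J(x,r')+\lambda_1(r''-r')\le I(x,r'')+C\log^2n.
\end{equation}
Since $J(x,r')\ge I(x,r')\ge I(x,r'')-\lambda_2(r''-r')$, it follows that $(\lambda_1-\lambda_2)(r''-r')\le C\log^2n$. Choose $B=C/(\lambda_1-\lambda_2)$, so that $r'\ge r$. Then \eqref{ELast} gives
\[
J(x,r)\le J(x,r')\le I(x,r)+(\lambda_2B+C)\log^2n.
\]
The finitely many remaining values of $n$ are covered by $\P\{G(x)\ge\rho_1n\}\ge\P\{\w\ge\rho_1\}^n>0$.
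\end{proof}

\appendix
\section{Two covering lemmas}

\begin{lem}\label{LCover}
Given a finite family of open intervals and a measure on $\R$, some pairwise disjoint subfamily covers at least half of the measure of the union.
\end{lem}

\begin{proof}
Take a minimal subfamily with the same union, and order it by left endpoints. By minimality, the odd-numbered intervals are pairwise disjoint, and so are the even-numbered ones.
\end{proof}

\begin{lem}\label{LLinks}
Let $\ell_0,\dots,\ell_{k-1}$ be independent nonnegative integer variables with $\P\{\ell_j\ge i\}\le\min\{1-c_0,C_0e^{-c_0i}\}$ for $i\ge1$. Say that $j$ covers $i$ if $j<i\le j+\ell_j$. Then all of $1,\dots,k$ are covered with probability at most $Ce^{-ck}$, where $c$ and $C$ depend only on $c_0$ and $C_0$.
\end{lem}

\begin{proof}
Let $\delta=\prod_{i\ge1}(1-\min\{1-c_0,C_0e^{-c_0i}\})>0$, and fix an integer $m$. A given point is covered by no $j$ with $\ell_j\le m$ with probability at least $\delta$. These events are independent for points that are multiples of $m$. So, outside an event of probability $Ce^{-ck}$, at least $\delta k/(2m)$ points are of this kind. The remaining indices cover at most $\sum_j\ell_j\one_{\{\ell_j>m\}}$ points. The summands are independent, have uniform exponential tails, and have means at most $\delta/(4m)$ once $m$ is large. By Chernoff's bound, the sum reaches $\delta k/(2m)$ with probability at most $e^{-ck}$.
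\end{proof}

\begin{thebibliography}{99}

\bibitem{Aga} P.~Agarwal. Large deviation principle for last passage percolation models. arXiv:2504.17172, 2025.

\bibitem{Ale} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25:30--55, 1997.

\bibitem{BR} R.~R. Bahadur and R.~Ranga Rao. On deviations of the sample mean. \emph{Ann. Math. Statist.} 31:1015--1027, 1960.

\bibitem{BT} J.~Baik and T.~Tripathi. One-point fluctuations for exponential last passage percolation under upper-tail conditioning. arXiv:2608.20552, 2026.

\bibitem{BBBK} J.~Baslingker, R.~Basu, S.~Bhattacharjee and M.~Krishnapur. Optimal tail estimates in $\beta$-ensembles and applications to last passage percolation. Preprint, 2024.

\bibitem{BG} R.~Basu and S.~Ganguly. Connecting eigenvalue rigidity with polymer geometry: diffusive transversal fluctuations under large deviation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59, 2023.

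\bibitem{vdB} J.~van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152:161--166, 1993.

\bibitem{CIV} M.~Campanino, D.~Ioffe and Y.~Velenik. Ornstein--Zernike theory for finite range Ising models above $T_c$. \emph{Probab. Theory Related Fields} 125:305--349, 2003.

\bibitem{CC} J.~T. Chayes and L.~Chayes. Ornstein--Zernike behavior for self-avoiding walks at all noncritical temperatures. \emph{Comm. Math. Phys.} 105:221--238, 1986.

\bibitem{CFF} F.~Comets, R.~Fern\'andez and P.~A. Ferrari. Processes with long memory: regenerative construction and perfect simulation. \emph{Ann. Appl. Probab.} 12:921--943, 2002.

\bibitem{DZ} J.-D. Deuschel and O.~Zeitouni. On increasing subsequences of i.i.d.\ samples. \emph{Combin. Probab. Comput.} 8:247--263, 1999.

\bibitem{EJS} E.~Emrah, C.~Janjigian and T.~Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285, 2020.

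\bibitem{GH} S.~Ganguly and M.~Hegde. Optimal tail exponents in general last passage percolation via bootstrapping \& geodesic geometry. \emph{Probab. Theory Related Fields} 186, 2023.

\bibitem{GHZ} S.~Ganguly, M.~Hegde and L.~Zhang. Brownian bridge limit of path measures in the upper tail of KPZ models. Preprint, 2023.

\bibitem{GS} N.~Georgiou and T.~Sepp\"al\"ainen. Large deviation rate functions for the partition function in a log-gamma distributed random potential. \emph{Ann. Probab.} 41:4248--4286, 2013.

\bibitem{Har} T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.} 56:13--20, 1960.

\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433, 2026.

\bibitem{Joh} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209:437--476, 2000.

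\bibitem{Kes} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4:960--969, 1963.

\bibitem{Liu} Z.~Liu. When the geodesic becomes rigid in the directed landscape. \emph{Electron. Commun. Probab.} 27, 2022.

\bibitem{Mar} J.~B. Martin. Limiting shape for directed percolation models. \emph{Ann. Probab.} 32:2908--2937, 2004.

\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.

\bibitem{OV} S.~Ott and Y.~Velenik. Potts models with a defect line. \emph{Comm. Math. Phys.} 362:55--106, 2018.

\bibitem{Rai} E.~M. Rains. A mean identity for longest increasing subsequence problems. Preprint, 2000.

\bibitem{Sep} T.~Sepp\"al\"ainen. Coupling the totally asymmetric simple exclusion process with a moving interface. \emph{Markov Process. Related Fields} 4:593--628, 1998.

\bibitem{Sto} C.~Stone. A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} 36:546--551, 1965.

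\end{thebibliography}

\end{document}
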